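\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ham}{{\rm Ham}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}

\title[Finite Hamiltonian Group Actions]{A Fixed Point Theorem and a Uniform Jordan Theorem for Finite Hamiltonian Group Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finite group of Hamiltonian diffeomorphisms of a closed symplectic $2n$-manifold has a normal abelian subgroup whose index is bounded in terms of $n$ alone. If its order is prime to $(n+1)!$, the group is abelian. If it is a $p$-group with $p>n+1$, its fixed locus has the same total mod $p$ Betti number as the manifold. The threshold $n+1$ is sharp. The symplectic input consists of two consequences of the integer-valued curve counts of Bai--Xu.
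\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Hamiltonian diffeomorphism group $\Ham(M,\omega)$ of a closed symplectic manifold is expected to resemble a compact connected Lie group (see \cite{LM}). Finite subgroups provide a severe test of this analogy. If a compact connected Lie group acts effectively on a manifold, Jordan's theorem implies that its finite subgroups are abelian up to an index bounded by a function of the dimension of the manifold. A finite subgroup of $\Ham(M,\omega)$ is not known to lie in such a Lie group, so it has to be studied directly. The relevant cohomological information is torsion, which rational curve counts do not see.

In \cite{BX1} Bai and Xu realized a proposal of Fukaya and Ono and defined integer-valued counts of pseudoholomorphic curves in arbitrary closed symplectic manifolds. These counts lead to Floer theory in every characteristic \cite{BX2,BX3}. In this paper we use them to show that the finite subgroups of $\Ham(M,\omega)$ obey the same kind of bounds as in the Lie case. Mundet i Riera \cite{Mun1} obtained bounds which depend on the topology of $M$. Ours depend only on its dimension, and we determine exactly which primes are exceptional.

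\subsection{Statement of the main results}

Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension $2n\geq 2$. No positivity or rationality is assumed.

\begin{thm}\label{thm:jordan}
For each $n$ there is a constant $J(n)$ such that the following holds for every $(M,\omega)$ of dimension $2n$ and every finite subgroup $G\subseteq \Ham(M,\omega)$.
\begin{enumerate}
\item {\bf (Uniform Jordan Property)} $G$ has a normal abelian subgroup of index at most $J(n)$ which is generated by $n$ elements.
\item {\bf (Commutativity)} If $|G|$ is prime to $(n+1)!$, then $G$ is abelian and is generated by $n$ elements.
\end{enumerate}
\end{thm}

This rests on a fixed point theorem. The Arnold conjecture supplies fixed points for a single Hamiltonian diffeomorphism. The next result supplies common fixed points for a group of them.

\begin{thm}\label{thm:fixed}
For each $n$ there is a constant $C(n)$ such that the following holds for every $(M,\omega)$ of dimension $2n$, every prime $p$, and every finite $p$-subgroup $G\subseteq\Ham(M,\omega)$.
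\begin{enumerate}
\item {\bf (Large Primes)} If $p>n+1$, then
\[
\dim H^*(M^G;\F_p)=\dim H^*(M;\F_p).
\]
In particular $G$ has a fixed point. Moreover, $G$ is abelian and is generated by $n$ elements.
\item {\bf (Small Primes)} If $p\leq n+1$, then $G$ has a normal abelian subgroup of index at most $C(n)$ which has a fixed point.
\end{enumerate}
\end{thm}

\begin{rem}\label{rem:sharp}
The threshold $n+1$ cannot be lowered in either theorem. For $p\le n+1$, let $G\subset PU(p)$ be generated by the cyclic permutation of the coordinates and the diagonal matrices whose entries are $p^2$-th roots of unity. This nonabelian $p$-group acts on $\CP^{p-1}\times\CP^{n+1-p}$ by Hamiltonian diffeomorphisms and has no fixed point. The Hamiltonian hypothesis is also needed: the symplectomorphism groups of $T^2\times S^2$ admit no Jordan constant independent of the symplectic form \cite{Mun2}.
\end{rem}

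\begin{rem}
We record the limits of these results. We do not compute $J(n)$. Theorem \ref{thm:jordan}(1) uses the classification of finite simple groups through \cite{MT}, while Theorems \ref{thm:jordan}(2) and \ref{thm:fixed} do not. Fixed points are obtained one prime at a time, and we do not prove that an arbitrary finite $G$ has a subgroup of bounded index with a fixed point. Finally, the analytic foundations are quoted from \cite{BX1,BX2,BX3}. The two statements we need are Theorems \ref{thm:floer} and \ref{thm:sphere} below.
\end{rem}

\subsection{Intuitions about the proof}

Floer theory in characteristic $p$ shows that each \emph{single} element of $G$ has a fixed locus with at least as much cohomology as $M$. The problem is to pass from elements to groups.

For large $p$ the essential case is $G=(\Z/p)^2$. Modulo nilpotent classes, the differentials computing $H_G^*(M;\F_p)$ are homogeneous polynomials of degree at most $n$ in two variables. Each of the $p+1$ subgroups of order $p$ provides a zero of these polynomials, so they vanish. The difficulty is to make sense of working modulo nilpotents, since $p$-fold Massey products of the nilpotent generators are not nilpotent. These products are responsible for the example on $\CP^{p-1}$. We show that there is no room for them when $p>n+1$.

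For small $p$ and abelian $G$ we average over the group. The total cohomology of all the components of all fixed loci is at most a bounded multiple of that of $M$. Each element of $G$ fixes a definite fraction of this total, so some component is fixed by a definite fraction of the elements.

\subsection{Applications}

The integral cohomology of a Hamiltonian fibration over $S^2$ splits \cite{AMS,BX1}, and \cite{BPX} extends this splitting, with field coefficients, to many rationally connected bases. We obtain a splitting over the classifying spaces of finite groups, whose reduced cohomology is entirely torsion.

\begin{cor}\label{cor:split}
Let $G\subseteq\Ham(M,\omega)$ be finite and let $p>n+1$. Then $H^*_G(M;\F_p)$ is isomorphic to $H^*(BG;\F_p)\otimes H^*(M;\F_p)$ as a module over $H^*(BG;\F_p)$.
\end{cor}

Theorem \ref{thm:jordan}(1) immediately gives a finiteness statement in which $M$ is allowed to vary.

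\begin{cor}
For each $n$, only finitely many nonabelian finite simple groups act nontrivially by Hamiltonian diffeomorphisms on closed symplectic $2n$-manifolds.
\end{cor}

\subsection{Relations with other work}

\subsubsection{Hamiltonian group actions}
The closest earlier result is Mundet i Riera's theorem \cite{Mun1} that each group $\Ham(M,\omega)$ has the Jordan property. We follow him in reducing to groups whose order has at most two prime factors. We know of no earlier bound for general $n$ which is independent of $M$. The Floer theory of a single Hamiltonian diffeomorphism of finite order was developed by Atallah--Shelukhin \cite{AS} for semipositive manifolds. Proposition \ref{prop:cyclic} follows their approach, and we claim no novelty for it. See \cite{BSWX} for dynamical applications of the integral theory.

\subsubsection{Birational geometry}
Our theorems parallel two results on birational automorphisms of rationally connected varieties of dimension $n$. Prokhorov--Shramov \cite{PS} deduced a uniform Jordan bound from the boundedness of Fano varieties, later proved by Birkar \cite{Bir}. J.~Xu \cite{Xu}, using a fixed point theorem of Haution \cite{Hau}, proved that finite $p$-subgroups are abelian of rank at most $n$ when $p>n+1$. These arguments use the minimal model program or the identity $\chi(\mc O)=1$. Neither is available here.

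\subsubsection{Transformation groups}
The twisted complexes of Section \ref{sec:core} are an $A_\infty$ version of the minimal Hirsch--Brown model \cite{AP}. Lemma \ref{lem:rank} is an argument of Browder \cite{Bro}. Lemma \ref{lem:auto} is modelled on Springer's use of regular eigenvectors \cite{Spr}. The count in Lemma \ref{lem:abelian} is related to the bounds on stabilizers in \cite{CMPS}, but we need an estimate which is linear in the Betti numbers.

\subsection{Plan of the paper}

Section \ref{sec:input} contains all the symplectic topology. Section \ref{sec:core} proves a topological statement on actions of $(\Z/p)^2$ and is the technical center of the paper. Large primes are treated in Section \ref{sec:large} and small primes in Section \ref{sec:small}. Theorem \ref{thm:jordan} is proved in Section \ref{sec:jordan}.

\section{Consequences of Integer-Valued Curve Counts}\label{sec:input}

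In Subsection \ref{ss:smith} we fix notation and recall Smith theory. In Subsections \ref{ss:floer} and \ref{ss:d2} we derive the two properties of Hamiltonian actions which are used later.

\subsection{Finite group actions}\label{ss:smith}

Fix a prime $p$ and put $k=\F_p$. Cohomology has coefficients in $k$ unless we say otherwise, and
\[
b(X):=\dim_k H^*(X).
\]

A finite subgroup $G\subseteq \Ham(M,\omega)$ acts trivially on $H^*(M)$ and on $H^*(M;\Z)$, because $\Ham(M,\omega)$ is connected. It preserves a compatible almost complex structure, so the components of fixed loci are closed symplectic submanifolds. The stabilizer of a point embeds in $U(n)$ through the tangent representation. In particular an abelian stabilizer is generated by $n$ elements. We regard $M$ as a finite $G$-CW complex.

If a finite $p$-group $G$ acts on a finite $G$-CW complex $X$, the Smith inequality states that $b(X^G)\le b(X)$.

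\begin{defn}
The action is \emph{maximal} if $b(X^G)=b(X)$.
\end{defn}

We use two standard facts about an elementary abelian $p$-group $V$ (see \cite{AP}). The action of $V$ is maximal if and only if $H^*_V(X)\to H^*(X)$ is surjective. In that case $V$ acts trivially on $H^*(X)$, and $H_V^*(X)$ is a free $H^*(V)$-module on any lift of a basis of $H^*(X)$. Secondly, the restriction $H^*_V(X)\to H^*_V(X^V)$ becomes an isomorphism after inverting the Bocksteins of all nonzero elements of $H^1(V)$.

\subsection{Cyclic groups}\label{ss:floer}

Let $\Lambda$ be the universal Novikov field over $k$, with variable $T$. We use the following part of integral Floer theory, reduced modulo $p$.

\begin{thm}[\cite{BX2,BX3}]\label{thm:floer}
Let $H$ be a nondegenerate Hamiltonian on $M$ and $J$ a compatible almost complex structure. There is a $\Z/2$-graded complex over $\Lambda$, with basis the contractible one-periodic orbits of $H$, which has the following properties.
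\begin{enumerate}
\item {\bf (Counting)} Each index one homotopy class of cylinders from $x$ to $y$, of energy $E$, contributes an integer multiple of $T^Ey$ to $\partial x$. The integer is zero if the compactified moduli space of Floer trajectories is empty. It is the usual signed count if that space consists of finitely many regular unbroken cylinders without bubbles.
\item {\bf (Rank)} The homology has dimension at least $b(M)$ over $\Lambda$.
\end{enumerate}
\end{thm}

The first property reflects the fact that the transversality condition of \cite[Theorem 1.1]{BX1} is the classical one away from orbifold points. For semipositive $M$ one can use classical Floer theory instead.

\begin{prop}\label{prop:cyclic}
If $g\in\Ham(M,\omega)$ has finite order, then $b(M^g)\geq b(M)$. In particular, cyclic $p$-subgroups of $\Ham(M,\omega)$ act maximally.
\end{prop}

\begin{proof}
Let $g=\phi^1$, where $\phi^t$ is the flow of a Hamiltonian $H$, and fix $J$. As $g$ is an isometry of some metric, each component $F$ of $M^g$ satisfies $T_xF=\ker(dg_x-1)$. Thus the loops $\gamma_x(t)=\phi^t(x)$, $x\in F$, form a Morse--Bott family of orbits. Choose disjoint small tubular neighborhoods $\mc U_F$ of these families in the loop space. The action one-form vanishes along each family, so it has a primitive on $\mc U_F$ which is zero on the family.

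There is $\epsilon>0$ such that the following holds for all $H'$ sufficiently close to $H$.
\begin{itemize}
\item Each one-periodic orbit $x$ of $H'$ lies in some $\mc U_F$, and the value $a(x)$ of the perturbed primitive satisfies $|a(x)|<\epsilon/4$.
\item Each stable Floer trajectory of energy at most $\epsilon$ has no sphere components and stays in a single $\mc U_F$.
\end{itemize}
Indeed, along a trajectory $u$ of small energy $\partial_s u$ is uniformly small, so every loop $u(s,\cdot)$ is close to an orbit of $H$. Choose $H'$ nondegenerate and such that Floer cylinders are regular \cite{FHS}.

A trajectory from $x$ to $y$ inside $\mc U_F$ has energy $a(x)-a(y)$, and all other trajectories have energy greater than $\epsilon$. In the basis $T^{-a(x)}x$ we therefore have
\[
\partial=\partial_0+O(T^{\epsilon/2}),
\]
where $\partial_0$ has entries in $k$. The rank of $\partial$ is at least that of $\partial_0$, so $b(M)\le\dim_k H(\partial_0)$ by {\bf (Rank)}. By {\bf (Counting)}, $\partial_0$ is the direct sum of the classical local Floer differentials of those $F$ whose orbits are contractible.

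The local Floer homology of a Morse--Bott family $F$ is the homology of $F$ with coefficients in the local system of orientation lines (see \cite{Poz,AS}). Here that local system is trivial. To see this, take a $g$-invariant compatible almost complex structure and push it forward by $d\phi^t$. This gives complex structures on the bundles $\gamma_x^*TM$, depending continuously on $x$, which are preserved by the linearized flow. The asymptotic operators are then complex linear, with kernels $T_xF$. The Cauchy--Riemann operators which define the orientation lines can be chosen complex linear too, so their determinant lines are canonically oriented. Hence $\dim_k H(\partial_0)\le b(M^g)$.

The last assertion follows from the Smith inequality.
\end{proof}

\subsection{The second differential}\label{ss:d2}

\begin{thm}[\cite{AMS}, {\cite[Theorem 7.1]{BX1}}]\label{thm:sphere}
If $P\to S^2$ is a Hamiltonian fibration with fiber $M$, then $H^*(P;\Z)\cong H^*(M;\Z)\otimes H^*(S^2;\Z)$ as graded groups.
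\end{thm}

\begin{cor}\label{cor:d2}
For every finite $G\subseteq\Ham(M,\omega)$, the differential $d_2$ vanishes in the mod $p$ Serre spectral sequence of $EG\times_GM\to BG$.
\end{cor}

\begin{proof}
The fibration is pulled back from the simply connected space $B\Ham(M,\omega)$. There $d_2$ is given by a degree two cohomology class with values in ${\rm Hom}(H^*(M),H^{*-1}(M))$. By the Hurewicz theorem such a class is detected by maps from $S^2$. Over $S^2$, Theorem \ref{thm:sphere} and universal coefficients give $b(P)=2b(M)$, so $d_2=0$.
\end{proof}

\section{Actions of $(\Z/p)^2$ in Low Dimensions}\label{sec:core}

In this section $p$ is odd and $G=(\Z/p)^2$. We prove the following purely topological statement. Subsection \ref{ss:model} constructs a graded model of the cochains of $G$, Subsection \ref{ss:tw} encodes an action as a twisted complex, and Subsection \ref{ss:proof} gives the proof.

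\begin{prop}\label{prop:core}
Let $X$ be a finite $G$-CW complex of dimension $d\le 2p-4$ on which every subgroup of order $p$ acts maximally. If $d=2p-4$, assume also that $d_2=0$ in the Serre spectral sequence of $EG\times_GX\to BG$. Then $G$ acts maximally.
\end{prop}

\subsection{A graded minimal model}\label{ss:model}

Let $\mf m\subset kG$ be the augmentation ideal. For $1\neq g\in G$ put
\[
x_g:=-\sum_{c\in\F_p^\times}c^{-1}g^c\in\mf m .
\]
Then $x_g\equiv g-1$ modulo $\mf m^2$, and the automorphism $h\mapsto h^c$ of $G$ multiplies $x_g$ by $c$. Choose a basis $g_1,g_2$ of $G$ and write $x_j=x_{g_j}$. Then
\[
kG=k[x_1,x_2]/(x_1^p,x_2^p),\qquad kC=k[x_g]/(x_g^p)\quad\text{for }C=\langle g\rangle .
\]
These presentations make $kG$ bigraded and $kC$ graded. The normalized bar cochain algebras $\mc A$ of $kG$ and $\mc A_C$ of $kC$ inherit these gradings, which we call \emph{internal}. Their cohomology algebras are
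\[
E=\textstyle\bigwedge(\theta_1,\theta_2)\otimes k[u_1,u_2],\qquad E_C=\bigwedge(\theta)\otimes k[u].
\]
The classes $\theta_j,\theta$ have degree $1$, and $u_j,u$ have degree $2$. The internal bidegrees of $\theta_1,\theta_2,u_1,u_2$ are $(1,0),(0,1),(p,0),(0,p)$. The internal degrees of $\theta,u$ are $1,p$.

Restriction to $C$ sends $\theta_j$ to multiples of $\theta$ and $u_j$ to $a_ju$ for some $a_j\in\F_p$. The point $[a_1:a_2]$ runs through all of $\mathbb P^1(\F_p)$ as $C$ varies. Indeed, the Bockstein identifies $E^2/k\theta_1\theta_2$ naturally with the dual of $G$.

\begin{lemma}\label{lem:model}
There are strictly unital minimal $A_\infty$-structures $(m_i)_{i\geq2}$ on $E$ and $E_C$, quasi-isomorphic to $\mc A$ and $\mc A_C$, and an $A_\infty$-morphism $(f_i)_{i\geq 1}:E\to E_C$ representing restriction, with the following properties.
\begin{enumerate}
\item The operations $m_i$ on $E$ preserve the internal bidegree.
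\item Each $f_i$ is a sum of maps lowering the total internal degree by $t(p-1)$ with $t\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply homotopy transfer \cite{Kel} to contractions of $\mc A$ and $\mc A_C$ which preserve the internal gradings. The resulting operations and the quasi-isomorphisms in both directions preserve these gradings. Define $f$ as the composite $E\to\mc A\to\mc A_C\to E_C$.

The automorphism $h\mapsto h^c$ multiplies a monomial of degree $j$ in $x_1,x_2$ by $c^j$. Hence $x_g$ is a combination of monomials of degrees $1+t(p-1)$ with $t\ge0$. So $kC\to kG$ raises degrees by nonnegative multiples of $p-1$, and the dual map $\mc A\to\mc A_C$ lowers them by such multiples.
\end{proof}

\subsection{Twisted complexes}\label{ss:tw}

We use the standard formalism of twisted complexes \cite[Section 3]{Sei}. A twisted complex over $E$ consists of a finite-dimensional graded vector space $H$ and a degree one element $\delta\in{\rm End}(H)\otimes E$. This element is strictly triangular and satisfies $\sum_i m_i(\delta,\dots,\delta)=0$. It defines the differential
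\begin{equation}\label{eq:diff}
y\longmapsto\sum_{i\ge2}m_i(\delta,\dots,\delta,y)
\end{equation}
on $H\otimes E$. An $A_\infty$-morphism $f$ sends $\delta$ to $f_*\delta=\sum_i f_i(\delta,\dots,\delta)$. Quasi-isomorphisms induce equivalences of the homotopy categories of twisted complexes. Signs will play no role.

Let $X$ be as in Proposition \ref{prop:core}, and put $H=H^*(X)$ and $H'=H^*(X^G)$. Both lie in degrees $0,\dots,d$. Every subgroup of order $p$ acts trivially on $H$, hence so does $G$.

The equivariant cochain complex $C^*(X)\otimes\mc A$ is a twisted complex over $\mc A$. By the perturbation lemma we may replace $C^*(X)$ by $H$. The new twisting element has no component in $\mc A^0$. Its component in $\mc A^1$ is the action of $\mf m$ on $H$, which is zero. Transferring to $E$ gives a twisted complex $(H,\delta)$ with
\[
\delta=\sum_e\delta_e\otimes e ,
\]
where $e$ runs over the monomials of $E$ of degree $|e|\geq2$. The map $\delta_e$ lowers the degree in $H$ by $|e|-1$. We call this number its \emph{drop}. A composite whose total drop exceeds $d$ is zero. The terms with $|e|=2$ give the Serre differential $d_2$.

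For each subgroup $C$ of order $p$, the twisted complex $(H,f_*\delta)$ computes $H^*_C(X)$. As $C$ acts maximally, $H^*_C(X)$ has the same dimension as $H\otimes E_C$ in every degree. So the differential vanishes. Applying it to $H\otimes 1$ gives
\begin{equation}\label{eq:zero}
f_*\delta=0\qquad\text{for every }C.
\end{equation}

The space $X^G$ corresponds to the twisted complex $(H',0)$. Restriction to $X^G$ is represented by a closed degree zero morphism
\[
\varphi=\sum_e\varphi_e\otimes e\in{\rm Hom}(H,H')\otimes E ,
\]
in which $\varphi_e$ has drop $|e|$. The cone of $\varphi$ computes $H^*_G(X,X^G)$ up to a shift.

\subsection{Proof of Proposition \ref{prop:core}}\label{ss:proof}

For a monomial $e$, let $\epsilon(e)\in\{0,1,2\}$ be the number of factors $\theta_j$ in $e$. Let $\delta^0$ and $\varphi^0$ be the parts of $\delta$ and $\varphi$ with $\epsilon(e)=0$. They are matrices over $R=k[u_1,u_2]$.

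\begin{lemma}\label{lem:poly}
We have $\delta^0=0$.
\end{lemma}

\begin{proof}
If all inputs have degree at least $2$, the output of $f_i$ has degree at least $i+1$. Hence the coefficient of $u$ in \eqref{eq:zero} is $a_1\delta_{u_1}+a_2\delta_{u_2}$. Varying $C$ gives $\delta_{u_1}=\delta_{u_2}=0$. Every other monomial of degree at least $2$ satisfies $|e|-1\geq 3-\epsilon(e)$. Thus
\begin{equation}\label{eq:drop}
\text{each nonzero }\delta_e\text{ has drop at least }3-\epsilon(e).
\end{equation}

Suppose that $f_i(e_1,\dots,e_i)$ has a nonzero component along a power $u^{a'}$. Let $a$ be the total exponent of $u_1,u_2$ in the inputs, and put $\epsilon=\sum_l\epsilon(e_l)$ and $s=a'-a$. The map $f_i$ has degree $1-i$. Together with Lemma \ref{lem:model}(2), this gives
\[
2s=\epsilon+1-i,\qquad ps=\epsilon-t(p-1)
\]
for some $t\geq0$. In terms of $\sigma=s+t$ these equations read
\[
\epsilon=p\sigma-t,\qquad i=1+(p-2)\sigma+t .
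\]
The first one shows that $\sigma\geq0$. If $\sigma=0$, then $t=\epsilon=0$ and $i=1$. If $\sigma\geq1$, then by \eqref{eq:drop} a nonzero composite $\delta_{e_1}\cdots\delta_{e_i}$ would have drop at least
\[
3i-\epsilon=3+(2p-6)\sigma+4t\geq 2p-3>d,
\]
which is impossible.

So modulo $\theta$, equation \eqref{eq:zero} says that $\delta^0(a_1u,a_2u)=0$. Each homogeneous component of $\delta^0$ therefore vanishes at all $p+1$ points of $\mathbb P^1(\F_p)$. A nonzero component of polynomial degree $m$ has drop $2m-1\le d$, so $m\le p-2$. Hence all components vanish.
\end{proof}

\begin{lemma}\label{lem:strict}
In the differential \eqref{eq:diff} of the cone of $\varphi$, all terms with $i\geq3$ vanish.
\end{lemma}

\begin{proof}
Consider such a term $m_i(e_1,\dots,e_i)$. The last input is the coefficient of $y$. The others label components of $\delta$, with at most one exception, which labels a component of $\varphi$. We show that the composite of these components has drop greater than $d$.

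Fix a monomial which occurs in the output. Let $s_j$ be its exponent of $u_j$ minus the total exponent of $u_j$ in the inputs. Let $\epsilon_j$ be the number of inputs containing $\theta_j$, and let $\epsilon_j'\in\{0,1\}$ be the exponent of $\theta_j$ in the output. Lemma \ref{lem:model}(1) gives
\[
\epsilon_j=ps_j+\epsilon_j',
\]
so $s_j\geq0$. Since $m_i$ has degree $2-i$, we get $i=2+(p-2)(s_1+s_2)$.

Suppose that $s_1+s_2\geq2$. Then at least $i-2\geq 2p-4$ components of $\delta$ occur. If $d<2p-4$, their total drop exceeds $d$. If $d=2p-4$, then $d_2=0$, so each has drop at least $2$, and the total drop again exceeds $d$.

Otherwise we may assume $(s_1,s_2)=(1,0)$. Then $i=p$, all inputs contain $\theta_1$, and at most one contains $\theta_2$. So each component of $\delta$ has drop at least $2$, except for at most one occurrence of $\delta_{\theta_1\theta_2}$, which has drop $1$. A component of $\varphi$, if present, has drop at least $1$. There are $p-1$ components altogether. The total drop is thus at least $2p-4$, and it is at least $2p-3$ if $\delta_{\theta_1\theta_2}$ does not occur. When $d=2p-4$ we have $\delta_{\theta_1\theta_2}=0$ by hypothesis. In all cases the drop exceeds $d$.
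\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:core}]
By Lemma \ref{lem:strict}, the complex $K=(H\oplus H'[-1])\otimes E$ of the cone is an ordinary differential graded module over the algebra $E$. Its differential is multiplication by $\left(\begin{smallmatrix}\delta&0\\ \varphi&0\end{smallmatrix}\right)$. It has a finite filtration whose quotients are free $E$-modules with zero differential.

Each cell of $X\setminus X^G$ has stabilizer of order at most $p$. So $\dim H^m_G(X,X^G)$ is bounded independently of $m$. The cohomology of $K$ is therefore a finitely generated graded $R$-module with bounded Hilbert function, and it is torsion.

Let $L$ be the fraction field of $R$. Then $K_L=K\otimes_RL$ is an acyclic $\Z/2$-graded module over $E_L=E\otimes_RL$. By the filtration above, ${\rm Hom}_{E_L}(K_L,K_L)$ is a finite extension of shifts of $K_L$, so it is acyclic. Hence $K_L$ is contractible, and it stays acyclic after we set $\theta_1=\theta_2=0$. By Lemma \ref{lem:poly} the resulting complex is
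\[
\varphi^0:H\otimes L\longrightarrow H'\otimes L .
\]
This map is thus an isomorphism, and $b(X)=b(X^G)$.
\end{proof}

\section{Large Primes}\label{sec:large}

In this section $p>n+1$, so $p$ is odd and $2n\le 2p-4$. We prove Theorem \ref{thm:fixed}(1) and Corollary \ref{cor:split}. We then bound the automorphisms of a $p$-subgroup which are induced by conjugation.

\subsection{Proof of Theorem \ref{thm:fixed}(1)}

We show by induction on $|G|$ that $G$ acts maximally on $M$. The cyclic case is Proposition \ref{prop:cyclic}. If $G$ is not cyclic, it has a normal subgroup $N$ with $G/N\cong(\Z/p)^2$. Consider the action of $G/N$ on $X=M^N$. By induction $b(X)=b(M)$. A subgroup of order $p$ in $G/N$ has the form $G'/N$ with $G'\neq G$. By induction again,
\[
b(X^{G'/N})=b(M^{G'})=b(M)=b(X).
\]
If $N$ is nontrivial, then $\dim X\le 2n-2<2p-4$. If $N$ is trivial, then $X=M$ and $d_2=0$ by Corollary \ref{cor:d2}. In both cases Proposition \ref{prop:core} applies and gives $b(M^G)=b(M)$.

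In particular $G$ has a fixed point, so it embeds in $U(n)$. The dimension of an irreducible representation of $G$ is a power of $p$, and $p>n$. So $G$ is conjugate into the diagonal torus. It is therefore abelian and generated by $n$ elements. \qed

\subsection{Proof of Corollary \ref{cor:split}}

\begin{lemma}\label{lem:formal}
If a finite abelian $p$-group $P$ acts maximally on a finite $P$-CW complex $X$, then $H_P^*(X)\to H^*(X)$ is surjective.
\end{lemma}

\begin{proof}
We use induction on $|P|$, the trivial group being clear. Let $V\cong(\Z/p)^r$ be the subgroup of elements of order dividing $p$. The algebra $H^*(P)$ is free of rank $2^r$ over a polynomial subalgebra $R$ on $r$ generators of degree two.

The group $P/V$ acts maximally on $X^V$, and $b(X^V)=b(X)$. By induction and the Leray--Hirsch theorem, $H^*_P(X^V)$ has rank $2^rb(X)$ over $R$. The stabilizers on $X\setminus X^V$ have rank less than $r$, so $H^*_P(X,X^V)$ is a torsion $R$-module. Hence $H_P^*(X)$ has rank $2^rb(X)$.

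In the derived category of $kP$-modules, $C^*(X)$ has a filtration whose quotients are $b(X)$ shifted copies of $k$. The associated spectral sequence starts from a free $R$-module of rank $2^rb(X)$. A first nonzero differential would lower the rank. So the spectral sequence degenerates, and the restriction map is surjective.
\end{proof}

Let $P$ be a Sylow $p$-subgroup of $G$. By Theorem \ref{thm:fixed}(1) and Lemma \ref{lem:formal}, each $a\in H^*(M)$ extends to $H^*_P(M)$. The transfer of an extension to $H_G^*(M)$ restricts to $[G:P]\,a$. So $H^*_G(M)\to H^*(M)$ is surjective, and the Leray--Hirsch theorem gives Corollary \ref{cor:split}. \qed

\subsection{Normalizers}

\begin{lemma}\label{lem:auto}
Let $P\subseteq\Ham(M,\omega)$ be a finite $p$-group with $p>n+1$. Suppose that $g\in\Ham(M,\omega)$ normalizes $P$ and has finite order prime to $p$. Then $g^{\,n!\,(n+1)!}$ centralizes $P$.
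\end{lemma}

\begin{proof}
The group $P$ is abelian. An automorphism of order prime to $p$ which fixes the elements of order $p$ is trivial. By Maschke's theorem it therefore suffices to treat an elementary abelian subgroup $V\subseteq P$ on which $g$ acts irreducibly.

Choose an eigenvector $v\in V\otimes\bar k$ of $g$, with eigenvalue $\lambda$. The linear forms in $V^*$ which vanish on $v$ form a proper $g$-invariant subspace. So no nonzero element of $V^*$ vanishes on $v$.

Let $\Pi$ be the set of components of $M^V$, which is nonempty. The quotient of $H^*(V)$ by the ideal generated by $H^1(V)$ is naturally ${\rm Sym}(V^*)$. Restricting to a point of each component gives a $g$-equivariant map
\[
\rho:H_V^*(M)\longrightarrow{\rm Sym}(V^*)\otimes k^{\Pi}.
\]
We view $\rho(a)$ as a polynomial map $V\otimes\bar k\to\bar k^\Pi$. By the localization theorem, $\rho$ becomes surjective after inverting the nonzero elements of $V^*$. Hence the vectors $\rho(a)(v)$ span $\bar k^\Pi$.

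Since $V$ acts maximally, $H^*_V(M)$ is generated over $H^*(V)$ by lifts $a_1,a_2,\dots$ of a homogeneous basis of $H^*(M)$. Averaging over $\langle g\rangle$, we may take these lifts to be $g$-invariant. If $a_i$ has odd degree, then $\rho(a_i)=0$. If it has degree $2j$, then $\rho(a_i)$ is homogeneous of degree $j\le n$, and
\[
g\cdot\rho(a_i)(v)=\rho(a_i)(gv)=\lambda^j\rho(a_i)(v).
\]
So $g$ has at most $n+1$ distinct eigenvalues on $\bar k^\Pi$. A cycle of length $m$ prime to $p$ has $m$ distinct eigenvalues. Thus all orbits of $g$ on $\Pi$ have length at most $n+1$.

It follows that $g^{(n+1)!}$ preserves a component $F$ of $M^V$. Use an almost complex structure invariant under $V$ and $g$. Then $g^{(n+1)!}$ permutes the characters of $V$ which occur in $TM|_F$. There are at most $n$ of them, and they separate the elements of $V$. Hence $g^{\,n!\,(n+1)!}$ acts trivially on $V$.
\end{proof}

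\section{Small Primes}\label{sec:small}

In this section $p$ is any prime, and \emph{bounded} means bounded by a function of $n$ and $p$. We bound the rank in Subsection \ref{ss:rank}, treat abelian groups in Subsection \ref{ss:abelian}, and finish the proof of Theorem \ref{thm:fixed} in Subsection \ref{ss:nonab}.

\subsection{The rank}\label{ss:rank}

\begin{lemma}\label{lem:rank}
Every finite abelian $p$-subgroup of $\Ham(M,\omega)$ is generated by $r:=2n^2+3n$ elements.
\end{lemma}

\begin{proof}
It suffices to show that $s\le r$ for a subgroup $V\cong(\Z/p)^s$. We estimate the integral Tate cohomology group $\hat H^0_V(M;\Z)$ in two ways.

Consider the spectral sequence with $E_2^{i,j}=\hat H^i(V;H^j(M;\Z))$. The group $E_2^{0,0}$ is $\Z/p^s$. It supports no differentials and receives at most $2n$ of them. They come from subquotients of
\[
\hat H^{-l}(V;H^{l-1}(M;\Z))=H_{l-1}(V;H^{l-1}(M;\Z)),\qquad 2\le l\le 2n+1.
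\]
The coefficient modules are trivial, so these groups are killed by $p$. Hence the exponent of $\hat H_V^0(M;\Z)$ is at least $p^{s-2n}$.

On the other hand, the skeleta of $M$ filter this group in at most $2n+1$ steps. Each quotient is a subquotient of a product of Tate cohomology groups of cell stabilizers. These stabilizers have order at most $p^n$, so each quotient is killed by $p^n$. Therefore $s-2n\le n(2n+1)$.
\end{proof}

\subsection{Abelian groups}\label{ss:abelian}

\begin{lemma}\label{lem:abelian}
A finite abelian $p$-group $A\subseteq\Ham(M,\omega)$ has a subgroup of index at most $c:=1+p^r+\dots+p^{rn}$ which has a fixed point.
\end{lemma}

\begin{proof}
Let $\mc F$ be the set of submanifolds which are components of $M^B$ for some subgroup $B\subseteq A$. For $F\in\mc F$, let $A_F$ be the subgroup which fixes $F$ pointwise. Then $F$ is a component of $M^{A_F}$. We claim that
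\begin{equation}\label{eq:linear}
\sum_{F\in\mc F}b(F)\le c\, b(M).
\end{equation}

Define a \emph{child} of $F$ to be a component of $F^B$, where $B\supset A_F$ is a subgroup which preserves $F$ and satisfies $[B:A_F]=p$. Children belong to $\mc F$ and have dimension at most $\dim F-2$. By Lemma \ref{lem:rank} there are fewer than $p^r$ choices of $B$. The Smith inequality then shows that the sum of $b(F')$ over the children $F'$ of $F$ is at most $p^rb(F)$.

Suppose that $F'\subsetneq F$ are both in $\mc F$. Then $A_{F'}\supsetneq A_F$. The group $A_{F'}$ permutes the components of $M^{A_F}$ and fixes a point of $F$, so it preserves $F$. Choosing $B$ inside $A_{F'}$, we see that $F'$ lies in a child of $F$. So every member of $\mc F$ is a descendant of $M$ of generation at most $n$. This proves \eqref{eq:linear}.

If $F$ is a component of $M^g$, then $g\in A_F$. Summing Proposition \ref{prop:cyclic} over $g\in A$ gives
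\[
|A|\,b(M)\le\sum_{g\in A}b(M^g)\le\sum_{F\in\mc F}|A_F|\,b(F)\le c\,b(M)\max_{F\in\mc F}|A_F| .
\]
Hence some $A_F$ has index at most $c$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fixed}(2)}\label{ss:nonab}

Let $G\subseteq\Ham(M,\omega)$ be a finite $p$-group and let $A$ be a maximal abelian normal subgroup. Then $A$ is its own centralizer, so $G/A$ embeds in ${\rm Aut}(A)$. For an abelian $p$-group $A$ generated by $r$ elements, every $p$-subgroup of ${\rm Aut}(A)$ is generated by $r(5r-1)/2$ elements \cite[Lemma 5]{Ros}. Hence every subgroup of $G$ is generated by $\nu:=r+r(5r-1)/2$ elements.

\begin{lemma}\label{lem:weyl}
If an abelian normal subgroup $A_0$ of $G$ has a fixed point $x$, then its centralizer has bounded index in $G$.
\end{lemma}

\begin{proof}
We construct connected closed symplectic submanifolds and subgroups
\[
M=F_0\supsetneq F_1\supsetneq\cdots\ni x,\qquad G=G_0\supseteq G_1\supseteq\cdots
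\]
such that $A_0$ and $G_i$ preserve $F_i$, the group $G_i$ acts trivially on $H^*(F_i)$, and $[G_i:G_{i+1}]$ is bounded.

Suppose that $F_i$ and $G_i$ are given, and let $K_i$ be the kernel of the action of $A_0$ on $F_i$. If $K_i=A_0$, we stop. Otherwise the $p$-group $G_i$ acts by conjugation on the nontrivial $p$-group $A_0/K_i$, so it centralizes a subgroup $Z$ of order $p$. The actions of $Z$ and $G_i$ on $F_i$ commute.

The group $G_i$ acts trivially on the page $H^*(Z;H^*(F_i))$ of the Serre spectral sequence, which has at most $2n+1$ nonzero rows. Let $\mf m$ be the augmentation ideal of $kG_i$. Then $\mf m^{2n+1}$ annihilates $H^*_Z(F_i)$. For $m>2n$ there are $G_i$-equivariant isomorphisms
\[
H^m_Z(F_i)\cong H^m_Z(F_i^Z)\cong H^*(F_i^Z).
\]
So $G_i$ acts on $H^*(F_i^Z)$ through its image in $1+\mf m/\mf m^{2n+1}$. Since $\dim \mf m^j/\mf m^{j+1}\le\nu^j$, this image has order at most $p^{\nu+\dots+\nu^{2n}}$. Let $G_{i+1}$ be the kernel of the action on $H^*(F_i^Z)$. It preserves every component of $F_i^Z$. Let $F_{i+1}$ be the component containing $x$. It is preserved by $A_0$, and $F_{i+1}\neq F_i$.

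The process stops after $s\le n$ steps. Then $A_0$ fixes $F_s$ pointwise, and $G_s$ permutes the characters of $A_0$ which occur in $TM|_{F_s}$. There are at most $n$ of them, and they separate the elements of $A_0$. So a subgroup of index at most $n!$ in $G_s$ centralizes $A_0$.
\end{proof}

Let $e$ be the least integer with $p^e\geq c$, and put $A_0=\{a^{p^e}:a\in A\}$. This subgroup is normal in $G$ and has index at most $p^{er}$ in $A$. It has a fixed point by Lemma \ref{lem:abelian}. By Lemma \ref{lem:weyl}, its centralizer $C_G(A_0)$ has bounded index in $G$.

The group $C_G(A_0)/A$ embeds in the group of automorphisms of $A$ which are trivial on $A_0$. Such an automorphism $\alpha$ is determined by the homomorphism $A/A_0\to A$, $a\mapsto\alpha(a)a^{-1}$. There are at most $p^{er^2}$ such homomorphisms. Hence $[G:A_0]$ is bounded in terms of $n$ and $p$. Taking the maximum over the primes $p\le n+1$ defines $C(n)$. \qed

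\section{Proof of Theorem \ref{thm:jordan}}\label{sec:jordan}

We now combine the results for different primes, beginning with the second assertion.

\subsection{Commutativity}

Suppose that $|G|$ is prime to $(n+1)!$, and let $P$ be a Sylow $p$-subgroup. By Theorem \ref{thm:fixed}(1), $P$ is abelian and generated by $n$ elements. So $N_G(P)/C_G(P)$ has order prime to $p$, and each of its elements is represented by some $g$ of order prime to $p$. The order of $g$ is also prime to $n!\,(n+1)!$. Lemma \ref{lem:auto} therefore shows that $g$ centralizes $P$.

By Burnside's transfer theorem, $G$ has a normal $p$-complement. This holds for every $p$ dividing $|G|$, so $G$ is the direct product of its Sylow subgroups. This proves (2).

\subsection{The uniform Jordan property}

Say that a class of finite groups is \emph{$d$-Jordan} if there is a constant $C$ such that each member has an abelian subgroup of index at most $C$ generated by $d$ elements.

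\begin{thm}[Mundet i Riera--Turull {\cite[Theorem 3.8]{MT}}]\label{thm:MT}
Let $\mc C$ be a class of finite groups which is closed under taking subgroups. Let $\mc T$ consist of those members of the form $P\rtimes Q$, where $P$ is a $p$-group and $Q$ is a $q$-group for distinct primes $p,q$, and either may be trivial. If $\mc T$ is $d$-Jordan, then so is $\mc C$.
\end{thm}

Let $\mc C$ be the class of finite groups which embed in $\Ham(M,\omega)$ for some $(M,\omega)$ of dimension $2n$, and consider $P\rtimes Q\in\mc T$. By Theorem \ref{thm:fixed} there are abelian subgroups $P_0\subseteq P$ and $Q_0\subseteq Q$ of index at most $C(n)$ which have fixed points. Each is generated by $n$ elements. Let $Q_1$ be the centralizer of $P$ in $Q_0$. We bound $[Q_0:Q_1]$ in terms of $n$.

If $p>n+1$, then $Q_0/Q_1$ has exponent dividing $n!\,(n+1)!$ by Lemma \ref{lem:auto}. Its order is therefore at most $(n!\,(n+1)!)^n$.

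If $p\le n+1$, then $P$ is generated by at most $n+\log_2C(n)$ elements. Its Frattini quotient thus has order bounded in terms of $n$. As $q\neq p$, the group $Q_0/Q_1$ acts faithfully on this quotient, so its order is bounded as well.

In both cases $P_0\times Q_1$ is an abelian subgroup of $P\rtimes Q$ whose index is bounded in terms of $n$. It is generated by $n$ elements, since the two factors have coprime orders. So $\mc T$ is $n$-Jordan, and by Theorem \ref{thm:MT} so is $\mc C$, with some constant $J_0(n)$. The intersection of the conjugates of an abelian subgroup of index at most $J_0(n)$ is normal and has index at most $J(n):=J_0(n)!$. It is again generated by $n$ elements. This proves (1). \qed

\end{document}
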